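\documentclass[11pt]{article}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\pf}{\noindent{\bf Proof. }}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\n}{{\mathfrak n}}
\newcommand{\s}{{\mathfrak s}}

\title{The Length of a Link Homotopy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Any two diagrams of link-homotopic links are joined by a sequence of Reidemeister moves and self-crossing changes. We show that the number of moves required is doubly exponential in the worst case. For diagrams with at most $n$ crossings and at most $n$ components, it lies between $2^{2^{cn}}$ and $2^{2^{Cn\log n}}$. For a fixed number $k$ of components there is a polynomial bound, but its degree must grow at least exponentially with $k$.

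To prove the lower bound, we build links whose longitudes carry out repeated squaring, and we color them by a nilpotent group in a way that fails at just two points. To prove the upper bound, we make the classification theorem of Habegger and Lin quantitative. We also show that a singly exponential number of moves suffices for string links and for homotopically trivial links.
\end{abstract}

\section{Introduction}

A theorem saying that certain moves generate an equivalence relation leaves open the question of how many moves are needed. For isotopy of links this question has been studied at length. Hass and Lagarias \cite{HLag} proved an exponential upper bound on the number of Reidemeister moves needed to untangle a diagram of the unknot, and Lackenby \cite{L1} reduced it to a polynomial. Coward and Lackenby \cite{CL} gave an explicit bound valid for all links. Recently Lackenby \cite{L2} found a polynomial bound for each link type, and asked whether one polynomial serves for all of them. The strongest known lower bound, due to Hass and Nowik \cite{HN}, is quadratic.

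In 1954 Milnor \cite{M1} introduced the coarser relation of `link homotopy', in which each component may pass through itself but not through the others. On diagrams it is generated by the Reidemeister moves together with self-crossing changes. Milnor classified links with at most three components up to link homotopy, Levine \cite{Lev} treated four components, and Habegger and Lin \cite{HL} gave an algorithm for any number. Their algorithm has since been made explicit for links with few components \cite{G,KM1,KM2}.

Much less is known about the number of moves. For one component the problem is that of simplifying a closed curve, where Chang and Erickson \cite{CE} showed that the answer has order $n^{3/2}$. In general the algorithm of Habegger and Lin implies that some computable bound exists, but we know of no explicit upper bound in the literature, and no superquadratic lower bound. (The crossing changes counted in \cite{BDMOV} measure something else: the distance between different homotopy classes.)

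Our goal is to find the true rate of growth. Since link homotopy discards all knotting and is governed by nilpotent groups, one might expect short homotopies. This expectation is wrong.

\begin{thm}\label{main}
There is a constant $C$ with the following properties.
\begin{itemize}
\item[(a)] For all $j\ge1$ and $t\ge2$ there are two link-homotopic diagrams, with $3j+3$ components and at most $C(j+t)$ crossings, that cannot be joined by fewer than $\frac12t^{2^j}$ Reidemeister moves and self-crossing changes.
\item[(b)] For all $n,k\ge2$, any two link-homotopic diagrams with at most $n$ crossings and at most $k$ components can be joined by at most $n^{k^{Ck}}$ such moves.
\end{itemize}
\end{thm}

Let $h(n)$ be the largest number of moves needed to join two link-homotopic diagrams with at most $n$ crossings and at most $n$ components. Taking $t=2$ in (a) and $k=n$ in (b), we obtain constants $c,C>0$ such that
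\[ 2^{2^{cn}}\;\le\;h(n)\;\le\;2^{2^{Cn\log n}} \]
for all large $n$. So in link homotopy there is no universal polynomial bound, nor even a universal exponential one. If instead we fix $j$ and let $t$ grow, we find that nine components can already require on the order of $n^4$ moves.

In Section \ref{groups} we review reduced groups and string links. In Section \ref{long} we prove part (a), using two features of conjugation: it respects the Reidemeister moves, and in a reduced group its commutators can be computed exactly as Lie brackets. In Section \ref{short} we prove part (b), first for string links and then for their closures. We finish in Section \ref{end} with two consequences and a description of what remains open.

\medskip\noindent{\bf Note:} Links are ordered and oriented. Link diagrams lie on the $2$-sphere and are considered up to isotopy of the sphere. In a group we write $g^h=h^{-1}gh$ and $[g,h]=g^{-1}h^{-1}gh$, while in a ring $[U,V]=UV-VU$. Iterated commutators and brackets are left-normed, so that $[g,h,l]=[[g,h],l]$. All constants implicit in $O(\cdot)$ or in the word `polynomial' are absolute.

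\section{Reduced Groups and String Links}\label{groups}

\subsection{Definitions}

\begin{defn}
A {\bf move} is a Reidemeister move, or the switch of a crossing whose two strands belong to the same component. The {\bf distance} between two link-homotopic diagrams is the least number of moves that joins them.
\end{defn}

We use the same terms for {\bf string links}. These are tangles in a box whose $i$th strand runs from the $i$th marked point on the top to the $i$th marked point on the bottom. Joining top to bottom without new crossings turns a string link $\sigma$ into its {\bf closure} $\hat\sigma$.

The group of a diagram has one generator for each arc. At a crossing of sign $\epsilon$ with over-arc $b$, the Wirtinger relation says that the incoming under-arc $a$ is followed by $a^{b^\epsilon}$. The {\bf word read along} a strand is the product of the letters $b^\epsilon$ at its undercrossings, taken in order. The {\bf reduced group} of the diagram is obtained by adding the relators $[a^u,b]$, where $a$ and $b$ are arcs of the same component and $u$ is any word. For the trivial string link with $k$ strands this is the {\bf reduced free group} $RF(k)$, with generators $x_1,\dots,x_k$.

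Let $A(k)$ be the ring of integer polynomials in noncommuting variables $X_1,\dots,X_k$, modulo all monomials in which a variable is repeated. It is free abelian of rank $k^{O(k)}$ for $k\ge2$, with the remaining monomials as a basis.

\begin{thm}[Milnor \cite{M1}]\label{milnor}\
\begin{itemize}
\item[(i)] The map $x_i\mapsto1+X_i$ embeds $RF(k)$ in the group of units of $A(k)$.
\item[(ii)] If a knot $K$ in the complement of a link $L$ represents the identity in the reduced group of $L$, then $L\cup K$ is link-homotopic to the split union of $L$ and an unknot.
\end{itemize}
\end{thm}

We identify $RF(k)$ with its image, and always denote the variable belonging to a generator by the corresponding capital letter. Note that $x_i^{-1}=1-X_i$. Hence the absolute values of the coefficients of a word of length $l$ add up to at most $(l+1)^k$, since each variable is taken from at most one position in the word.

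\begin{thm}[Habegger--Lin {\cite[Section 1]{HL}}]\label{hl}\
\begin{itemize}
\item[(i)] The reduced group of a string link $\sigma$ with $k$ strands is $RF(k)$, with the top arcs as the generators $x_i$.
\item[(ii)] Let the {\bf longitude} $\ell_i\in RF(k)$ be the value of the word read along the $i$th strand, with $x_i$ set equal to $1$. The $i$th bottom arc is then $\phi_\sigma(x_i):=x_i^{\ell_i}$. Link homotopy classes of string links form a group $H(k)$, with inverses given by reflection. The map $\sigma\mapsto\phi_\sigma$ identifies $H(k)$ with the group of automorphisms of $RF(k)$ that conjugate each generator and fix $x_1\cdots x_k$.
\item[(iii)] Deleting the last strand gives a split surjection $H(k)\to H(k-1)$, and the last longitude identifies its kernel with $RF(k-1)$.
\end{itemize}
\end{thm}

Deleting strands corresponds to setting their generators equal to $1$. Repeated use of (iii) lets us {\bf comb} a string link. Suppose that the elements obtained from each $\ell_i$ by setting $x_{i+1},\dots,x_k$ equal to $1$ are given by words of total length $l$. Then $\sigma$ is link-homotopic to a pure braid with at most $2kl$ crossings, in which the strands take turns winding around the earlier ones along these words. In particular, if all these elements are trivial then so is $\sigma$.

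\subsection{Commutators and Brackets}

The following lemma lets us ignore both the choice of meridians and the influence of strands added later in a construction.

\begin{lem}\label{bracket}
Let $S_1,\dots,S_m$ be distinct variables, and let $s_i\in RF(k)$ be any conjugate of $1+S_i$. Let $g=1+U+U'\in RF(k)$, where each monomial of $U$ consists of exactly the variables other than $S_1,\dots,S_m$, and each monomial of $U'$ contains some $S_i$. Then
\[ [g,s_1,\dots,s_m]=1+[U,S_1,\dots,S_m]. \]
\end{lem}

\pf When $m=0$ we have $U'=0$, and there is nothing to prove. Otherwise
\[ [g,s_1]=1+g^{-1}s_1^{-1}[U+U',\,s_1-1], \]
and $s_1-1$ is the sum of $S_1$ and longer monomials containing $S_1$. Expanding the right side gives $1+[U,S_1]+U''$. Every monomial of $U''$ contains one of $S_2,\dots,S_m$, since otherwise it would repeat a variable. Now apply induction to $[g,s_1]$. \qed

We say that a nonconstant element of $A(k)$ is {\bf full} if each of its monomials contains every variable. If $U$ and $V$ are full, then $1+U$ is central and $(1+U)(1+V)=1+U+V$.

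\section{Long Homotopies}\label{long}

We shall construct a link whose last component $K$ is trivial in the reduced group of the others, but only because one relation can be applied an enormous number of times. Section \ref{seams} provides a way to count these applications during an arbitrary sequence of moves. Section \ref{squaring} constructs the link, and Section \ref{lower} carries out the count.

Several ingredients have precedents. Colorings by conjugation are the basic example in Joyce's theory of quandles \cite{J}, and Carter, Elhamdadi, Saito and Satoh \cite{CESS} used colorings to bound the number of third Reidemeister moves. The failure of a coloring to lift to a central extension is how cocycle invariants are interpreted in \cite{CENS}. Counting relators in a central extension is a standard way to bound Dehn functions from below \cite{BMS}. Repeated squaring is the source of the doubly exponential examples of Mayr and Meyer \cite{MM} for commutative semigroups, and Freedman and Krushkal \cite{FK} used repeated doubling to obtain exponential lower bounds for embeddings.

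\subsection{Colorings with Seams}\label{seams}

Fix a group $\Gamma$, a central element $z\in\Gamma$ of infinite order, and abelian normal subgroups $M_1,\dots,M_{k-1}$ containing $z$.

\begin{defn}
Let $D$ be a link diagram with $k$ components, the last of which is $K$. A {\bf coloring with $s$ seams} consists of:
\begin{itemize}
\item $s$ points of $D$, called {\bf seams}, that avoid $K$ and the crossings,
\item a label in $\Gamma$ for each piece obtained by cutting the arcs at the seams,
\end{itemize}
such that:
\begin{itemize}
\item the labels on the $i$th component lie in $M_i$, and those on $K$ equal $1$,
\item the Wirtinger relation holds at every crossing,
\item the two labels at each seam differ by a factor of $z^{\pm1}$.
\end{itemize}
The coloring has {\bf charge} $N$ if the word read along $K$ has the value $z^N$.
\end{defn}

Since $z$ is central, the charge does not depend on where we start reading.

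\begin{lem}\label{charge}
Suppose that $D$ has a coloring with $s\ge1$ seams and charge $N$. Then at least $|N|/s$ moves are needed to pass from $D$ to a diagram in which $K$ has no crossings.
\end{lem}

\pf We may slide a seam through a crossing, multiplying the labels that it passes by $z^{\pm1}$. The result is again a coloring, because $z$ is central. The charge changes by $\pm1$ if the strand carrying the seam passes over $K$ at this crossing, and is otherwise unchanged.

Next consider a move made in a disk that contains no seams. For a Reidemeister move, the labels outside the disk extend to the new diagram in the usual way. The new labels are conjugates of old labels on the same component, and the value of the word read along $K$ is preserved. At a self-crossing the labels commute, so neither strand changes its label there. Thus we may switch that crossing and keep both the labels and the charge.

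In the disk of any move, each strand passes through crossings at most twice. So each seam can be slid out of the disk through at most one crossing. It follows that the coloring can be carried along any sequence of moves, with the charge changing by at most $s$ at each move. When $K$ has no crossings, the charge is zero. \qed

\subsection{Links that Square}\label{squaring}

Fix $j\ge1$ and $t\ge2$, and put $N_i=t^{2^i}$. Our strands will be, in order,
\[ y,\quad a_1,b_1,f_1,\quad\dots,\quad a_j,b_j,f_j,\quad e,\quad K. \]
We give each generator the name of its strand. Starting from $p_0=y^t$ and $q_0=y$, define
\begin{align*}
p_i&=[p_{i-1},a_i,b_i,f_i],\\
q_i&=[q_{i-1},b_i,a_i,f_i],\\
r_i&=[q_{i-1},a_i,b_i]\,[p_{i-1},b_i,a_i]^{-1}.
\end{align*}
By Lemma \ref{bracket} we have $p_i=1+P_i$, $q_i=1+Q_i$ and $r_i=1+R_i$, where $P_0=tY$, $Q_0=Y$ and
\begin{align*}
P_i&=[P_{i-1},A_i,B_i,F_i],\\
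Q_i&=[Q_{i-1},B_i,A_i,F_i],\\
R_i&=[Q_{i-1},A_i,B_i]-[P_{i-1},B_i,A_i].
\end{align*}
These words are exponentially long, but they can be drawn economically.

\begin{lem}\label{draw}
There is a string link diagram $\sigma$, with the strands above and $O(j+t)$ crossings, such that:
\begin{itemize}
\item[(i)] once the strands after $b_i$ are deleted, $a_i$ and $b_i$ have no crossings;
\item[(ii)] once the strands after $f_i$ are deleted, the longitude of $f_i$ is $r_i$;
\item[(iii)] once $K$ is deleted, the longitude of $e$ is $q_j$;
\item[(iv)] the longitude of $K$ is $[p_j,e]$.
\end{itemize}
\end{lem}

\pf We place $j+1$ boxes side by side. For $i\le j$, the strands $a_i,b_i,f_i$ run from the top to the bottom of the $i$th box. Three thin fingers of $f_i$ pass through its right wall and end in three unknotted tips just inside the next box. We shall arrange that two fixed loops in this wall represent $p_i$ and $q_i$ once the strands after $f_i$ are deleted. These elements are central in the reduced group of the remaining strands, so base points do not matter.

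Suppose that $2\le i\le j$, and let $p,q$ be the two loops in the left wall of the $i$th box. Draw $a_i$ and $b_i$ straight, to the right of the three tips, and choose meridians $a,b$ for them in the box. Route $f_i$ within the box so that its longitude is given by the loop
\[ [q,a,b]\,[p,b,a]^{-1}. \]
By Lemma \ref{bracket} this longitude is $r_i$.

Now choose a meridian $f$ of $f_i$, and loops $g,g'$ in the box that avoid all the strands and become $[p,a,b]$ and $[q,b,a]$ when $f_i$ is deleted. Take the base point on the right wall. Each of $f$, $f^g$ and $f^{g'}$ is represented by a loop that follows a path to $f_i$, circles it, and returns. Make the three paths embedded, and disjoint apart from the base point. Then pull three fingers of $f_i$ along them and out through the wall near the base point. This isotopy turns $f,f^g,f^{g'}$ into standard loops in the wall. By Lemma \ref{bracket}, the loops
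\[ (f^g)^{-1}f=[g,f],\qquad (f^{g'})^{-1}f=[g',f] \]
represent $p_i$ and $q_i$, as required.

None of these choices depends on $i$, so we may use one picture for all the boxes with $2\le i\le j$. The first box is built in the same way, except that it contains the straight strand $y$ in place of the tips, with $p=y^t$ and $q=y$. The strand $f_1$ and the three paths use $p^{\pm1}$ a bounded number of times. We draw each use as a coil of $t$ turns around its own short piece of $y$, so this box has $O(t)$ crossings. In the last box we route $e$ along $q$, and then route $K$ along the commutator of $p$ with a meridian of $e$. This takes a bounded number of crossings, and Lemma \ref{bracket} gives (iv). \qed

Let $\tau$ be $\sigma$ with $K$ deleted. For the rest of this section, $\ell_x$ denotes the longitude of the strand $x$ in $\tau$, and $RF$ and $A$ are the reduced free group and the ring on the letters $y,a_1,\dots,e$.

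\begin{lem}\label{trivial}
The element $[p_j,e]$ is trivial in the reduced group of $\hat\tau$.
\end{lem}

\pf The reduced group of $\hat\tau$ is a quotient of $RF$ in which $[\ell_x,x]=1$ for every $x$. For full elements $U,V\in A$, write $U\equiv V$ if $1+U-V$ belongs to $RF$ and is trivial in this quotient. This relation is congruence modulo an additive subgroup.

Let $\mathbf S$ stand for a list, in any order, of all the variables that come after $F_i$. By Lemma \ref{draw}(ii), the element $[\ell_{f_i},f_i]$ equals $1+[R_i,F_i]$ plus monomials containing a variable of $\mathbf S$. Taking commutators with the corresponding generators and applying Lemma \ref{bracket}, we obtain $[R_i,F_i,\mathbf S]\equiv0$. That is,
\begin{equation}\label{swap}
[Q_{i-1},A_i,B_i,F_i,\mathbf S]\equiv[P_{i-1},B_i,A_i,F_i,\mathbf S].
\end{equation}

We claim that $[P_i,\mathbf S]\equiv N_i[Q_i,\mathbf S]$ for every such list. For $i=0$, where $\mathbf S$ lists the variables after $Y$, this holds because $P_0=tQ_0$. For $i\ge1$ we use the claim for $i-1$, then (\ref{swap}), and then the claim for $i-1$ again:
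\begin{align*}
[P_i,\mathbf S]&\equiv N_{i-1}[Q_{i-1},A_i,B_i,F_i,\mathbf S]\\
&\equiv N_{i-1}[P_{i-1},B_i,A_i,F_i,\mathbf S]\\
&\equiv N_{i-1}^2[Q_{i-1},B_i,A_i,F_i,\mathbf S]=N_i[Q_i,\mathbf S].
\end{align*}
Thus $[p_j,e]=[q_j,e]^{N_j}$ in the quotient. But $[q_j,e]=[\ell_e,e]$ is trivial there. \qed

\subsection{The Lower Bound}\label{lower}

The last proof used the relation $[\ell_e,e]=1$ a total of $N_j$ times. To see that this cannot be avoided, we construct a group in which $[\ell_e,e]$ is central of infinite order.

Let $W$ be the free abelian group with basis $v,w,u_0,\dots,u_j$ together with $\alpha_i,\beta_i,\gamma_i$ for $1\le i\le j$. We let the variables act on $W$ on the right by
\[
\begin{array}{rll}
Y\colon& v\mapsto u_0,\\
A_i\colon& u_{i-1}\mapsto\alpha_i,& \beta_i\mapsto\gamma_i,\\
B_i\colon& u_{i-1}\mapsto\beta_i,& \alpha_i\mapsto N_{i-1}\gamma_i,\\
F_i\colon& \gamma_i\mapsto u_i,\\
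E\colon& u_j\mapsto w,
\end{array}
\]
where each variable kills the basis vectors not listed for it. A monomial with a repeated variable acts as zero, so this defines a representation $\rho$ of $A$. It has the following property:
\begin{itemize}
\item[$(*)$] A monomial containing $Y$ acts as zero unless it is an initial segment of a monomial $YT_1F_1\cdots T_jF_jE$, where each $T_i$ is $A_iB_i$ or $B_iA_i$.
\end{itemize}
Let $Z$ send $v$ to $w$ and kill the other basis vectors, and put $z=1+Z$. From $(*)$ and induction on $i$ we see that $\rho(Q_i)$ sends $v$ to $u_i$ and kills the other basis vectors, and that $\rho(P_i)=N_i\,\rho(Q_i)$. Both terms of $R_i$ therefore send $v$ to $N_{i-1}\gamma_i$. Hence
\begin{equation}\label{values}
\rho(R_i)=0,\qquad \rho([q_j,e])=z,\qquad \rho([p_j,e])=z^{N_j}.
\end{equation}
Let $\Gamma=\rho(RF)$. The element $z\in\Gamma$ is central and has infinite order. For each generator $x$, the conjugates of $\rho(x)$ together with $z$ generate an abelian normal subgroup $M_x$.

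\begin{lem}\label{color}
The diagram $\hat\sigma$ has a coloring with two seams and charge $N_j$.
\end{lem}

\pf By Theorem \ref{hl}(i), the representation $\rho$ labels the arcs of $\tau$ so that all the Wirtinger relations hold. Labelling $K$ by $1$ extends this to $\sigma$. The strand $x$ begins with the label $\rho(x)$ and ends with $\rho(x)\rho([\ell_x,x])^{-1}$. We compute this discrepancy for $x\ne y$.

Setting $y=1$ makes all the words $r_i$ and $q_j$ trivial. By Lemma \ref{draw} and combing, deleting $y$ from $\tau$ leaves a homotopically trivial string link. So if $\ell_x=1+\Lambda$, every monomial of $\Lambda$ contains $Y$. Since
\[ [\ell_x,x]=1+\ell_x^{-1}x^{-1}(\Lambda X-X\Lambda), \]
property $(*)$ gives $\rho([\ell_x,x])=1+\rho(\Lambda X)$. It also shows that a monomial of $\Lambda$ contributes only if all its variables come before $X$, except that $B_i$ is allowed when $X=A_i$. By Lemma \ref{draw}, the sum of these monomials is $0$ when $x$ is $a_i$ or $b_i$, is $R_i$ when $x=f_i$, and is $Q_j$ when $x=e$. So by (\ref{values}) the strands $a_i,b_i,f_i$ end with the labels they began with, while $e$ ends with $\rho(e)z^{-1}$.

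The product of the top labels equals the product of the bottom labels, by Theorem \ref{hl}(ii). Since $z$ is central, $y$ must end with $\rho(y)z$. We thus obtain a coloring of $\hat\sigma$ with seams on the closing arcs of $y$ and $e$. Its charge is $N_j$ by Lemma \ref{draw}(iv) and (\ref{values}). \qed

\noindent{\bf Proof of Theorem \ref{main}(a). } Let $D=\hat\sigma$, and let $D'$ consist of $\hat\tau$ and a circle without crossings. Both have $3j+3$ components and $O(j+t)$ crossings. They are link-homotopic by Lemma \ref{trivial} and Theorem \ref{milnor}(ii). Their distance is at least $N_j/2$ by Lemmas \ref{charge} and \ref{color}. \qed

\section{From String Links to Links}\label{short}

We turn to the upper bound. In Sections \ref{polygons} and \ref{derivations} we show that link-homotopic string link diagrams are a singly exponential distance apart. The second exponential enters only because different string links can have the same closure. Habegger and Lin describe this ambiguity by a group action, which we estimate in Section \ref{unipotent} and apply in Section \ref{upper}.

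\subsection{Polygonal Homotopies}\label{polygons}

As in \cite{HLag}, it is convenient to work in space and count moves afterwards.

\begin{defn}
A {\bf polygonal homotopy of size $N$} is a link homotopy made of at most $N$ stages. During each stage the strands are polygonal paths, with at most $N$ vertices in all, and each vertex moves with constant velocity. A strand may meet itself, and consecutive vertices may coincide.
\end{defn}

A link homotopy that is linear on each of $N$ triangles gives a polygonal homotopy of size $O(N)$: we begin a new stage whenever time passes a vertex of the triangulation.

\begin{lem}\label{count}
If a polygonal homotopy of size $N$ joins two links, or two string links, with regular projections, then their diagrams are at distance $O(N^4)$.
\end{lem}

\pf Disjointness of the strands is an open condition, so we may put the initial and final positions of every stage in general position. The end of one stage and the start of the next are then close to the same paths. We join them by one more generic stage, using a common subdivision with at most $2N$ vertices.

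During a generic stage the diagram changes by one move at a time. A change occurs only when a vertex crosses an edge in projection, when three edges are concurrent in projection, or when two edges of one strand meet. Each such event is a zero of a nonzero polynomial of bounded degree in time, determined by at most three edges. So each stage contributes $O(N^3)$ moves. \qed

\subsection{Derivations}\label{derivations}

\begin{defn}
In a group presentation, a {\bf derivation of size $N$} is a sequence of at most $N$ words of length at most $N$. Each is obtained from the one before by inserting or deleting a subword of the form $aa^{-1}$, $a^{-1}a$ or $r^{\pm1}$, where $a$ is a generator and $r$ is a relator.
\end{defn}

For reduced groups we always use the presentation given in Section \ref{groups}. We first convert derivations into moves, and then find short derivations.

\begin{lem}\label{realize}
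Let $\sigma$ be a string link diagram with at most $m$ crossings and at most $m$ strands. Let $K$ be its last strand and $\tau$ the rest. Suppose that the word in the arcs of $\tau$ read along $K$ can be reduced to the empty word by a derivation of size $N$. Then a number of moves polynomial in $m+N$ changes $\sigma$ into $\tau$ with a straight strand added on the right.
\end{lem}

\pf By F\'ary's theorem we may draw $\sigma$ with $O(m)$ straight edges. Realize $\tau$ in the plane of the diagram, apart from small dips at its undercrossings, and choose a base point above that plane. Represent each arc by a `lasso': a straight tail from the base point, followed by a small triangle around the arc and the tail in reverse. A word of length $l$ is then represented by a loop with $O(l)$ edges.

Since $K$ may pass through itself, we can pull the parts of $K$ between its underpasses beneath $\tau$ up to the base point, and slide each underpass along its arc to the chosen lasso. This takes $O(m^2)$ triangles. Now $K$ runs to the base point, traverses the loop of its word, and runs to its endpoint. By Lemma \ref{count}, it suffices to realize each step of the derivation by a polygonal homotopy of polynomial size. An insertion is a deletion run backward, so we consider deletions.

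The loop of $aa^{-1}$ or $a^{-1}a$ contracts along itself. The loop of a Wirtinger relator contracts with $O(m)$ triangles, by sliding its lassos to the crossing.

The loop of $[a^u,b]$ is the commutator of two lassos around the same strand, where the tail of the first now has $O(N)$ edges. Perturb the two lassos, moving all their copies together, so that the union of their tails is an embedded path and they avoid the rest of $K$. They remain attached to the base point by a short segment, traversed once in each direction. A thin neighborhood of this path and the two small spanning triangles is a ball that meets $\tau$ in two arcs. This ball, with its contents, is the image of one of finitely many models under a piecewise linear embedding with $O(N)$ simplices.

In the model we use Milnor's homotopy, keeping the boundary fixed. Push the first arc over the second by a second Reidemeister move. The commutator becomes conjugate to the quotient of two meridians of the second arc, one between the new crossings and one outside them. Switch both crossings, which is allowed because the arcs belong to one strand. The two meridians are now homotopic, so the loop contracts. Finally, return the arcs to their places. This is a fixed piecewise linear homotopy, so its image under the embedding has $O(N)$ triangles. \qed

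The next lemma is a quantitative form of the substitution process of \cite{M2} and of Theorem \ref{milnor}(i).

\begin{lem}\label{derive}
Let $\tau$ be a string link diagram with $k$ strands and at most $m$ crossings, where $m\ge\max(k,2)$.
\begin{itemize}
\item[(i)] Each arc can be changed into a word of length $m^{O(k)}$ in the top arcs by a derivation of size $m^{O(k^2)}$.
\item[(ii)] A word of length $l$ in the top arcs that is trivial in $RF(k)$ can be reduced to the empty word by a derivation of size $(l+2)^{O(k)}$.
\end{itemize}
\end{lem}

\pf (i) For a set $S$ of strands, let $\mathcal P_S$ be the presentation of the reduced group with every arc outside $S$ added as a relator. We show by induction on $s=|S|$ that in $\mathcal P_S$ each arc can be changed into a word in the top arcs, using at most $T_s$ steps and words of length at most $L_s$. Here $L_0=T_0=1$ and
\[ L_s=O(mL_{s-1}),\qquad T_s=O(mL_sT_{s-1}). \]
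The case $s=k$ then gives (i).

An arc outside $S$ is simply deleted. An arc on a strand $i\in S$ is changed by at most $m$ Wirtinger relations into $x_i^u$, where $u$ has length at most $m$. By induction we can rewrite the letters of $u$, one at a time, in $\mathcal P_{S\setminus\{i\}}$. Each step $u'\to u''$ of this rewriting gives a derivation from $x_i^{u'}$ to $x_i^{u''}$ in $\mathcal P_S$. Indeed, if the step is already allowed in $\mathcal P_S$, we perform it in both $u'$ and $(u')^{-1}$. Otherwise it inserts or deletes a letter $b^{\pm1}$ on the $i$th strand, after some initial segment $u_1$ of $u'$. We then use the relator $[x_i^{u_1},b]$ and $O(L_s)$ free insertions and deletions. This proves the recurrences.

(ii) The word is freely equal to a product $w_0\prod_s(x_k^{\epsilon_s})^{u_s}$ with at most $l$ factors after $w_0$, where $\epsilon_s=\pm1$ and the words $w_0,u_s$ in $x_1,\dots,x_{k-1}$ have length at most $l$. The word $w_0$ is trivial in $RF(k-1)$, and we remove it by induction. Write the remaining product as $x_k^\theta$, where $\theta=\sum\epsilon_su_s$ lies in the integral group ring of the free group. The relators allow us to reorder and cancel the factors of any such product at a cost polynomial in its length. In the image of $x_k^\theta$ in $A(k)$, the monomials that begin with $X_k$ add up to $X_k\theta$. So $\theta$ maps to zero in $A(k-1)$.

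Work in the group ring, with $X_i=x_i-1$. Expand each $u_s$ from left to right using
\[ x_i=1+X_i,\qquad x_i^{-1}=1-X_i+X_ix_i^{-1}X_i, \]
and set a term aside, without expanding it further, as soon as some $X_i$ occurs in it twice. At each moment at most $(l+1)^k$ terms of $u_s$ have not been set aside. The terms that survive to the end cancel in $\theta$, since $\theta$ vanishes in $A(k-1)$. In each term that was set aside, multiply out all the factors $X_{i'}=x_{i'}-1$ except one repeated pair. This expresses $\theta$ as a signed sum of $(l+2)^{O(k)}$ elements $uX_ivX_iv'$, where $u,v,v'$ are words of length $O(l+k)$.

Each such element is removed at a cost polynomial in $l+k$. To see this, note that $x_k^{uX_iv}=[x_k^u,x_i]^v$ is freely equal to a product of two conjugates of $x_i^{\pm1}$. Two relators show that it commutes with $x_i$, and this says that $x_k^{uX_ivX_i}$ is trivial. The total size is $(l+2)^{O(k)}$, and the sizes for the $k$ stages of the induction add. \qed

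\begin{prop}\label{strings}
Two link-homotopic string link diagrams with $k$ strands and at most $m\ge\max(k,2)$ crossings are at distance $m^{O(k^2)}$.
\end{prop}

\pf Suppose first that $\sigma$ is homotopically trivial. The word read along its last strand is then trivial in the reduced group of the other strands. By Lemmas \ref{derive} and \ref{realize} we can straighten the last strand in $m^{O(k^2)}$ moves, leaving the diagram of the others as it was. Repeating this, we reach the trivial diagram in $m^{O(k^2)}$ moves.

In general, let $\sigma$ and $\sigma'$ be link-homotopic, and let $\eta$ be the reflection of $\sigma'$. Both $\eta\sigma'$ and $\sigma\eta$ are homotopically trivial, so we may pass from $\sigma$ to $\sigma\eta\sigma'$ and then to $\sigma'$. \qed

\subsection{Unipotent Groups}\label{unipotent}

Orbit problems for arithmetic groups are decidable by the work of Grunewald and Segal \cite{GS}. We need an explicit estimate in the unipotent case.

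\begin{lem}\label{orbit}
Let $d,\nu,B\ge2$, and let $\R^d=V_0\supset V_1\supset\dots\supset V_\nu=0$ be coordinate subspaces. Let $\g$ be a Lie algebra of matrices with $\g V_i\subset V_{i+1}$, spanned by integer matrices with entries bounded by $B$. Let $v,v'\in\Z^d$ have entries bounded by $B$. If some integer matrix $\gamma\in\exp\g$ takes $v$ to $v'$, then there is one with entries bounded by $B^{(d\nu^\nu)^{O(1)}}$.
\end{lem}

\pf We use the maximum norm on vectors and the associated operator norm. Let $\s_i$ be the space of $X\in\g$ with $Xv=0$ that raise the filtration by at least $i$. By Cramer's rule there is an $M=B^{O(d^3)}$ such that, for each $i$:
\begin{itemize}
\item any solvable congruence $Xv'\equiv u\pmod{V_i}$ has a solution $X\in\g$ with $\|X\|\le M\|u\|$;
\item $\s_i$ has a basis of integer matrices of norm at most $M$.
\end{itemize}

We begin by finding a small real solution. Put $g_0=1$, and suppose that $g_i\in\exp\g$ satisfies $g_iv\equiv v'\pmod{V_i}$. Since $g_iv$ is in the orbit of $v'$, we have $g_iv=e^Yv'$ for some $Y\in\g$. The operator $(e^Y-1)/Y$ and its inverse preserve the filtration. Hence $Yv'\in V_i$, and $Yv'\equiv g_iv-v'\pmod{V_{i+1}}$. Choose a solution $X$ of this last congruence with $\|X\|\le2MB\|g_i\|$, and put $g_{i+1}=e^{-X}g_i$. Then
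\[ g_{i+1}v\equiv v'\pmod{V_{i+1}},\qquad \|g_{i+1}\|\le(3MB\|g_i\|)^{\nu+1}. \]
So $g=g_\nu$ takes $v$ to $v'$, and $\|g\|\le(3MB)^{(\nu+1)^{\nu+1}}$.

Now $\gamma^{-1}g$ lies in the stabilizer of $v$, which is $\exp\s_1$. By rounding coordinates, any $Y\in\s_i$ can be written as $Y_1+Y_2$, with $Y_1,Y_2\in\s_i$, where $Y_1$ is $\nu!$ times an integer matrix and $\|Y_2\|\le\nu!\,d^2M$. Then $e^{Y_1}$ is an integer matrix, and $e^Y\in e^{Y_1}(\exp\s_{i+1})e^{Y_2}$. Applying this for $i=1,\dots,\nu-1$ gives $\gamma^{-1}g=\lambda\mu$. Here $\lambda\in\exp\s_1$ is an integer matrix, and $\mu$ is a product of fewer than $\nu$ matrices of the form $e^{Y_2}$. The integer matrix $\gamma\lambda=g\mu^{-1}$ takes $v$ to $v'$ and satisfies the stated bound. \qed

To apply this we recognize $H(r)$, for $r\ge2$, as the group of integer points of a unipotent group. Let $L$ be the Lie algebra generated by the variables in $A(r)\otimes\R$. Let $\mathcal N$ consist of the algebra automorphisms $\phi$ of $A(r)\otimes\R$ that fix $x_1\cdots x_r$ and satisfy
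\[ \phi(X_i)=g_i^{-1}X_ig_i\quad\text{for some }g_i\in\exp L. \]
We may assume that $g_i$ does not involve $X_i$. The monomials of $\phi(X_i)$ that begin with $X_i$ then add up to $X_ig_i$, so the coefficients of $g_i$ are matrix entries of $\phi$. It follows that $\mathcal N$ is a Zariski closed group of unipotent matrices. Thus $\mathcal N=\exp\n$, where $\n$ consists of the derivations that kill $x_1\cdots x_r$ and send each $X_i$ into $[X_i,L]$. By Cramer's rule, $\n$ is spanned by integer matrices with entries bounded by $2^{r^{O(r)}}$. Since $x_i=\exp X_i$, each $\phi_\Sigma$ with $\Sigma\in H(r)$ extends to an integer matrix in $\mathcal N$, which we again call $\phi_\Sigma$.

\begin{lem}\label{braid}
If $\phi\in\mathcal N$ is an integer matrix with entries bounded by $M\ge2$, then $\phi=\phi_\Sigma$ for a pure braid $\Sigma$ with $M^{r^{O(r)}}$ crossings.
\end{lem}

\pf Let $|g|$ denote the sum of the absolute values of the coefficients of $g$. Suppose that $g\in\exp L$ has integer coefficients and that $g-1$ has no terms of degree less than $s$. Its part of degree $s$ lies in $L$, so it can be written as
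\[ \sum_J n_J[X_{j_1},\dots,X_{j_s}], \]
where $J$ runs over the sequences of distinct indices that begin with their least member. The number $n_J$ is the coefficient of $X_{j_1}\cdots X_{j_s}$ in $g$, and hence is an integer. The word $g'=\prod_J[x_{j_1},\dots,x_{j_s}]^{n_J}$ has length at most $2^{r+1}|g|$. Moreover, $(g')^{-1}g-1$ has no terms of degree less than $s+1$, and $|(g')^{-1}g|\le(2^{r+2}|g|)^{r+1}$.

After $r$ such steps, each $g_i$ has been written as a word of length $M^{r^{O(r)}}$ in the generators. So $\phi$ comes from a string link with longitudes $g_i$, by Theorem \ref{hl}(ii). Combing this string link gives the required braid. \qed

\subsection{The Upper Bound}\label{upper}

A string link $\sigma$ with $k$ strands can be bent, without new crossings, into a {\bf cup}. This is a tangle with all $2k$ endpoints on top, whose $i$th strand joins the points $i$ and $2k+1-i$. A {\bf cap} is a cup turned upside down. Placing the trivial cap on the cup of $\sigma$ gives $\hat\sigma$. Placing a string link $\Sigma$ with $2k$ strands on that cup gives a new cup, and thus a new string link $\Sigma\cdot\sigma$. We write $1$ for the trivial string link.

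\begin{thm}[Habegger--Lin {\cite[Section 2]{HL}}]\label{markov}
The closures of $\sigma,\sigma'\in H(k)$ are link-homotopic if and only if some $\Sigma\in H(2k)$ satisfies $\Sigma\cdot1=1$ and $\Sigma\cdot\sigma=\sigma'$.
\end{thm}

We now express these conditions linearly. Including the top of the cup in its complement gives a ring homomorphism $\pi_\sigma\colon A(2k)\to A(k)$, with
\[ \pi_\sigma(x_i)=x_i,\qquad \pi_\sigma(x_{2k+1-i})=\phi_\sigma(x_i)^{-1}\qquad(1\le i\le k). \]
Being a retraction, $\pi_\sigma$ is determined by its kernel. By Theorem \ref{hl}(ii), this kernel therefore determines $\sigma$ up to link homotopy. Including the cup of $\sigma$ in that of $\Sigma\cdot\sigma$ induces an automorphism $\alpha$ of $A(k)$ that conjugates each generator, and
\begin{equation}\label{action}
\pi_{\Sigma\cdot\sigma}=\alpha\circ\pi_\sigma\circ\phi_\Sigma^{-1}.
\end{equation}
In particular, $\ker\pi_{\Sigma\cdot\sigma}=\phi_\Sigma(\ker\pi_\sigma)$. The same discussion applies to caps, where placing $\Sigma$ underneath acts on kernels by $\phi_\Sigma^{-1}$. The trivial cap and the trivial cup have the same kernel. So if $\Sigma\cdot1=1$, then the trivial cap with $\Sigma$ underneath is link-homotopic to the trivial cap.

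\medskip\noindent{\bf Proof of Theorem \ref{main}(b). } Adding circles without crossings does not decrease the distance, since we can erase them from any sequence of moves. So we may assume that both diagrams have exactly $k$ components. In each diagram, pull a short piece of every component over the rest of the link, so that these pieces cross a small disk in parallel, in order and in the same direction. This takes a number of moves polynomial in $n+k$. The diagrams have now become closures $\hat\sigma$ and $\hat\sigma'$, where $\sigma$ and $\sigma'$ have at most $m$ crossings, for some $m$ with $k\le m\le n^{O(k)}$.

By Lemma \ref{derive}(i), the elements $\phi_\sigma(x_i)$ are words of length $m^{O(k)}$. So the matrix entries of $\pi_\sigma$ are bounded by $m^{O(k^3)}$, and the same holds for $\pi_{\sigma'}$ and $\pi_1$.

Let $\mathcal U$ be the group of all linear automorphisms $\alpha$ of $A(k)\otimes\R$ such that $\alpha-1$ raises degrees, and take $r=2k$ in the definition of $\mathcal N$. The group $\mathcal N\times\mathcal U\times\mathcal U$ acts on pairs of linear maps from $A(2k)\otimes\R$ to $A(k)\otimes\R$ by
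\[ (\phi,\alpha,\beta)\colon\ (\pi,\pi')\longmapsto(\alpha\circ\pi\circ\phi^{-1},\ \beta\circ\pi'\circ\phi^{-1}). \]
Add to this representation the defining representations of the three factors, so that the entries of $\phi$, $\alpha$ and $\beta$ are among its matrix entries. Filter maps by how much they raise degrees, and the added summands by degree. We are then in the situation of Lemma \ref{orbit}, with
\[ v=(\pi_\sigma,\pi_1),\quad v'=(\pi_{\sigma'},\pi_1),\quad d=k^{O(k)},\quad \nu=3k+1,\quad B=m^{k^{O(k)}}, \]
where $v$ and $v'$ are zero in the added summands.

Theorem \ref{markov} and (\ref{action}) provide an integer solution. Hence there is an integer solution $(\phi,\alpha,\beta)$ with entries bounded by $m^{k^{O(k)}}$. By Lemma \ref{braid}, we have $\phi=\phi_\Sigma$ for a pure braid $\Sigma$ with $m^{k^{O(k)}}$ crossings. Since $\alpha$ and $\beta$ are invertible, $\phi$ takes $\ker\pi_\sigma$ to $\ker\pi_{\sigma'}$ and preserves $\ker\pi_1$. Therefore $\Sigma\cdot\sigma=\sigma'$ and $\Sigma\cdot1=1$ in $H(k)$.

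Finally, regard $\hat\sigma$ as the trivial cap on the cup of $\sigma$. First change the trivial cap into the trivial cap with $\Sigma$ underneath. Then regard $\Sigma$ as part of the cup, and change that cup into the cup of $\sigma'$. The result is $\hat\sigma'$. Each of these two changes relates link-homotopic string link diagrams with $k$ strands and $m^{k^{O(k)}}$ crossings. By Proposition \ref{strings}, they take $m^{k^{O(k)}}=n^{k^{O(k)}}$ moves in all. \qed

\section{Crossings, Trivial Links and Isotopy}\label{end}

We end with two consequences. The first is that our examples require large diagrams as well as many moves.

\begin{cor}
There is a constant $c>0$ such that, for $t=2$ and all large $j$, every sequence of moves joining the two diagrams of Theorem \ref{main}(a) passes through a diagram with at least $c\,2^j/j$ crossings.
\end{cor}

\pf There are $(m+k)^{O(m+k)}$ diagrams with $k$ components and at most $m$ crossings. A sequence of such diagrams can be shortened until none is repeated. So $(m+k)^{O(m+k)}\ge2^{2^j-1}$, where $k=3j+3$, and the bound on $m$ follows. \qed

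The second is that the doubly exponential behavior cannot occur in the trivial homotopy class.

\begin{cor}
A diagram of a homotopically trivial link, with $k$ components and $n\ge1$ crossings, can be changed into one without crossings in $(n+k)^{O(k^2)}$ moves.
\end{cor}

\pf Make the diagram into a closure $\hat\sigma$ as above. By Theorem \ref{markov}, $\sigma$ is homotopically trivial, so Proposition \ref{strings} applies. \qed

Our results place $\log\log h(n)$ between constant multiples of $n$ and $n\log n$, and we have not closed this gap. The factor $\log n$ comes from the factorial rank of $A(k)$, whereas our examples use only exponentially many orderings of the variables. A construction that runs through factorially many orderings might show that the upper bound is sharp.

The examples also say nothing about Lackenby's question for isotopy. Lemma \ref{trivial} depends on discarding every monomial with a repeated variable, and it is the self-crossing changes that permit this.

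\end{document}
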